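\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ee}{\epsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Exponents of finite locally free group schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Grothendieck asked whether a finite locally free group scheme of order $n$ is killed by $n$. A counterexample of order $4$ was announced in 2026. We prove that every such group scheme is killed by $n^4$, and by $n^3$ if the base ring contains a field. For order $p^2$, with $p$ any prime, we find the exact answer. The group scheme is always killed by $p^3$, it need not be killed by $p^2$, and it is killed by $p^2$ when the base has characteristic $p$. This settles Grothendieck's question, with the optimal exponent, for every cube-free order.
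\end{abstract}

\maketitle

\section{Introduction}

Lagrange's theorem implies that a finite group of order $n$ is killed by $n$. Grothendieck asked whether the same is true for finite locally free group schemes; see \cite[Exp.~VIII, 7.3.1]{SGA3}. It is true over a field, and hence over a reduced base \cite[Exp.~VII$_\mathrm{A}$, 8.5]{SGA3}. Deligne proved it for commutative group schemes, and Oort and Tate for prime order \cite{OT}. Schoof \cite{Schoof} proved it over Artinian local rings $(R,\m)$ of residue characteristic $p$ with $\m^p=p\m=0$, and Torti \cite{Torti} treated a family of noncommutative special fibers. In 2026, Mathew \cite{Mathew} announced a group scheme of order $4$, found with AI assistance, that is not killed by $4$. Two problems remain. One is to find a statement that replaces Lagrange's theorem in general. The other is to decide for which orders, and over which rings, the original statement survives.

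In this paper, we give a polynomial bound for the first problem and solve the second for all cube-free orders. For order $p^2$ we adapt the method by which Wang \cite{Wang} and Nguyen, Wang and Wang \cite{NWW} classify connected Hopf algebras of small dimension. They regard the deviation of a comultiplication from a standard formula as a class in the second Hochschild cohomology of a coalgebra. They then restrict this class by comparing it with commutators and $p$th powers. We make the same two comparisons over an Artinian ring, where Nakayama's lemma turns them into exact identities.

{\bf Preliminary.}
Base rings are commutative. A \emph{group scheme of order $n$} over $R$ is a group scheme $G=\Spec A$ with $A$ locally free of rank $n$. We write $I$ for the augmentation ideal of $A$ and $A^*$ for the dual Hopf algebra. We say that $G$ is \emph{killed by $N$} if $g^N=1$ for every $R$-algebra $S$ and every $g\in G(S)$. Elements of $A^{\otimes r}$ are regarded as functions of $r$ points of $G$. Thus, for $u\in A$, the function $u(gh)$ is $\Delta(u)$. For a prime $p$, put
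\[
\omega(s,t)=\frac{(s+t)^p-s^p-t^p}{p}\in\Z[s,t],\qquad \omega(x)=\omega(x\otimes1,\,1\otimes x).
\]

Section 2 collects the results that we quote. Section 3 treats arbitrary orders, and Sections 4, 5 and 6 treat order $p^2$.

{\bf Main results.}
For arbitrary order, we study the characteristic polynomial of translation by a point $g$. It is controlled by the ideals that measure how far the powers of $g$ are from the identity.

\begin{thm}\label{general}
Every group scheme of order $n$ is killed by $n^4$. If the base ring contains a field, it is killed by $n^3$.
\end{thm}

We know of no earlier bound that is polynomial in $n$. The next theorem shows that $n$ itself fails for every square of a prime. The construction lifts the Frobenius kernel of a degenerate $ax+b$ group to characteristic $p^2$.

\begin{thm}\label{example}
For every prime $p$, there is a group scheme of order $p^2$ over the Artinian local ring
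\[
\Z[a_1,a_2]\big/\big(a_1^{2p},\ a_2^{2p},\ p-a_1^pa_2^p\big)
\]
that is not killed by $p^2$.
\end{thm}

Conversely, we show that every deformation of $\alpha_p\times\alpha_p$ is commutative modulo one ideal and has the shape of this construction modulo a second ideal. The product of the two ideals is zero. This gives the sharp upper bounds.

\begin{thm}\label{sharp}
Let $p$ be a prime and let $G$ be a group scheme of order $p^2$ over a ring $R$.
\begin{itemize}
\item[(1)] $G$ is killed by $p^3$.
\item[(2)] If $pR=0$, then $G$ is killed by $p^2$.
\end{itemize}
\end{thm}

\begin{cor}\label{cubefree}
Let $n$ be cube-free. The least positive integer that kills every group scheme of order $n$ is
\[
n\prod_{p^2\mid n}p,
\]
where $p$ runs over primes. Over rings containing a field, every group scheme of order $n$ is killed by $n$.
\end{cor}

\begin{rem}
No priority is claimed for the case $p=2$ of Theorem \ref{example}. The example of \cite{Mathew} also has two skew-primitive coordinates attached to one group-like element, and it suggested our construction. That work is cited from memory, and no proof below depends on it. The filtration in Lemma \ref{determinant} is an elementary version of the Verschiebung filtration on Witt vectors with coefficients; compare \cite{DKNP}.
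\end{rem}

We do not determine the optimal exponent when $n$ is divisible by the cube of a prime, and we do not claim that the bounds in Theorem \ref{general} are sharp. In particular, for such $n$ we leave open Grothendieck's question over rings containing a field.

\section{Background for finite group schemes}

This section records the known facts that we use.

\begin{thm}\cite[\S1 and Theorem 1]{OT}\label{Deligne}
A commutative group scheme of order $n$ is killed by $n$. A group scheme of prime order is commutative.
\end{thm}

\begin{prop}\cite[\S3.7]{Tate}, \cite[\S14.4]{Wat}\label{connected}
Let $G$ have order $n$ over an Artinian local ring with algebraically closed residue field $\kk$. Then $G$ has a connected normal subgroup scheme $G^0$, of some order $q$, such that $G/G^0$ is constant of order $n/q$. If $\kk$ has characteristic zero, then $q=1$. If $\kk$ has characteristic $p$, then $q=p^r$, and the coordinate ring of $G^0_\kk$ has the form
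\[
\kk[x_1,\dots,x_e]\big/\big(x_1^{p^{r_1}},\dots,x_e^{p^{r_e}}\big),\qquad r_i\ge1,\quad \sum r_i=r.
\]
\end{prop}

In particular, if $G^0$ is killed by $N$, then $G$ is killed by $(n/q)N$.

\begin{lem}\label{artin}
Let $\Lambda$ be $\Z$ or a prime field. Suppose that $g^N=1$ whenever $G$ has order $n$ over an Artinian local $\Lambda$-algebra $R$ with algebraically closed residue field and $g\in G(R)$. Then every group scheme of order $n$ over a $\Lambda$-algebra is killed by $N$.
\end{lem}
\begin{proof}
After base change, the point to be tested is a section. The group scheme and this section descend to a finitely generated $\Lambda$-algebra. By Krull's intersection theorem, such an algebra embeds in the product of the Artinian quotients of its local rings. Each of these has a faithfully flat Artinian local extension with algebraically closed residue field \cite[$0_{\mathrm{III}}$, 10.3.1]{EGA}.
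\end{proof}

Let $\kk$ have characteristic $p$. The coordinate ring of $\alpha_p\times\alpha_p$ is $\bar A=\kk[x_1,x_2]/(x_1^p,x_2^p)$, with $x_1,x_2$ primitive. Its \emph{monomial basis} consists of the $x^\alpha$ with $0\le\alpha_1,\alpha_2<p$. Up to sign, the first differential of the Hochschild complex of this coalgebra is
\[
d^1(u)=\Delta(u)-u\otimes1-1\otimes u .
\]

\begin{prop}\cite[Proposition 6.2]{Wang}, \cite[Proposition 2.7]{NWW}\label{cohomology}
The kernel of $d^1$ is spanned by $x_1,x_2$. The classes of $\omega(x_1)$, $\omega(x_2)$ and $x_1\otimes x_2$ form a basis of $\mathrm H^2(\kk,\bar A)$.
\end{prop}

The $\omega(x_j)$ and all coboundaries are symmetric tensors. Hence, if $\gamma$ is a nonsymmetric linear combination of the $x_i\otimes x_j$, then $\omega(x_1),\omega(x_2),\gamma$ are linearly independent modulo coboundaries.

\begin{lem}\label{free}
Let $(R,\m)$ be Artinian local, and let $P_1,P_2\in R[\xi_1,\xi_2]$ satisfy $P_i\equiv\xi_i^p\pmod\m$. Then $R[\xi_1,\xi_2]/(P_1,P_2)$ is free on the monomials $\xi^\alpha$ with $0\le\alpha_1,\alpha_2<p$.
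\end{lem}
\begin{proof}
The Koszul complex of $P_1,P_2$ consists of free $R$-modules and is acyclic in positive degrees modulo $\m$. Since $\m$ is nilpotent, it is acyclic in positive degrees, and the quotient is free. Any lift of a basis modulo $\m$ is a basis.
\end{proof}

For an element $u$ of a finite free $R$-module, the \emph{content} $\ct(u)$ is the ideal generated by the coordinates of $u$. It does not depend on the basis. In a finite free algebra, commutative or not, we have $\ct(uv)\subseteq\ct(u)\ct(v)$.

\section{$G$ has arbitrary order}

In this section, $A$ is free of rank $n$ over $R$. A point $g\in G(R)$ is an algebra map $A\to R$, and so a group-like element of $A^*$. Set
\[
J(g)=g(I)=\ct(g-1).
\]
This is the smallest ideal modulo which $g$ is the identity. Clearly $J(g^k)\subseteq J(g)$ for all $k$.

Let $\sigma$ be the algebra automorphism of $A$ given by $(\sigma a)(x)=a(gx)$. Let $\fd_k$ be the ideal of $A$ generated by the elements $\sigma^k(a)-a$. Over $A/\fd_k$, the universal point $x$ satisfies $g^kx=x$, so $g^k=1$. Therefore
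\begin{equation}\tag{3a}\label{3a}
J(g^k)A\subseteq\fd_k .
\end{equation}
We let elements of $A$ act on $A$ by multiplication. As operators, $\sigma^k a=\sigma^k(a)\sigma^k$.

\begin{lem}\label{determinant}
Let $s=\lfloor\log_2n\rfloor$. For $0\le i\le s$, let $f_i\in R$ lie in $J(g^k)$ for every $k\le n$ with $2^i\le k<2^{i+1}$. Then $(f_0f_1\cdots f_s)^n=0$.
\end{lem}
\begin{proof}
We work in the multiplicative group of $R[t]/(t^{n+1})$. For $k\ge1$ and $a\in A$, put
\[
D_k(a)=\det(1-t^ka\sigma^k).
\]
Let $U_i$ be the subgroup generated by the $D_k(a)$ with $k\ge2^i$. Then $U_{s+1}=1$.

The operators $\sum_k t^ka_k\sigma^k$ form a ring. An operator $1+\sum_{k\ge m}t^ka_k\sigma^k$ is a product of factors $1-t^kb_k\sigma^k$ with $k\ge m$, as one sees by removing its terms in order of degree. So its determinant lies in $U_i$ whenever $m\ge2^i$. Apply this, with $m=2k$, to
\[
(1-t^ka\sigma^k)(1-t^kb\sigma^k)\big(1-t^k(a+b)\sigma^k\big)^{-1}.
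\]
It follows that, for $k\ge2^i$, the map $D_k\colon A\to U_i/U_{i+1}$ is a group homomorphism.

Next, the identity $\det(1-XY)=\det(1-YX)$ gives
\[
D_k(ab)=\det(1-t^kb\sigma^ka)=D_k\big(b\,\sigma^k(a)\big).
\]
The elements $b(\sigma^k(a)-a)$ generate $\fd_k$ additively. Hence $D_k(\fd_k)\subseteq U_{i+1}$ for $k\ge 2^i$.

The substitution $t\mapsto f_it$ sends $D_k(a)$ to $D_k(f_i^ka)$. By \eqref{3a} and the hypothesis, it maps $U_i$ into $U_{i+1}$. Apply these substitutions in turn to $D_1(1)\in U_0$. With $f=f_0\cdots f_s$, we obtain
\[
\det(1-tf\sigma)=1\quad\text{in } R[t]/(t^{n+1}).
\]
The coefficient of $t^n$ is $\pm f^n\det\sigma$, and $\det\sigma$ is a unit.
\end{proof}

\begin{lem}\label{cotangent}
We have $nI\subseteq I^2$.
\end{lem}
\begin{proof}
For any point $g$ and any $a,b\in A$, we have
\[
\tr\big(b\,\sigma(a)\sigma\big)=\tr(b\sigma a)=\tr(ab\sigma).
\]
So $\tr(u\sigma)=0$ for $u\in\fd_1$, and \eqref{3a} gives $J(g)\tr(\sigma)=0$. Also $\tr(\sigma)\equiv n\pmod{J(g)}$. Hence $nJ(g)\subseteq J(g)^2$. Now extend the base to $A$ and take for $g$ the universal point, for which $J(g)=I$.
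\end{proof}

For the next two propositions, $(R,\m)$ is Artinian local with algebraically closed residue field of characteristic $p$. The group scheme $G$ is connected of order $q=p^r>1$, and $g\in G(R)$.

\begin{prop}\label{cube}
If $pR=0$, then $g^{q^3}=1$.
\end{prop}
\begin{proof}
Since $G$ is connected, $g\equiv1\pmod\m$. If $p\nmid m$, then $1+g+\dots+g^{m-1}$ is a unit of $A^*$, so $J(g^m)=J(g)$. Applying this to powers of $g$, we see that $J(g^k)$ depends only on the $p$-part of $k$.

Let $s=\lfloor\log_2q\rfloor$. For $0\le i\le s$, let $w_i$ be the largest power of $p$ dividing some $k\le q$ with $2^i\le k<2^{i+1}$. Then $J(g^{w_i})\subseteq J(g^k)$ for all such $k$. We claim that $\sum w_i\le pq$. For $p=2$ the sum is $2q-1$. For $p\ge3$ we have $\sum_{i<s}w_i<2^{s+1}\le2q$ and $w_s\le q$, so the sum is less than $3q$.

Put $h=g^{pq}$. For every power $w$ of $p$ we have $g^w-1=(g-1)^w$. Therefore
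\[
J(h)=\ct\big((g-1)^{pq}\big)\subseteq\prod_{i=0}^s\ct\big((g-1)^{w_i}\big)=\prod_{i=0}^sJ(g^{w_i}).
\]
By Lemma \ref{determinant} and the additivity of $q$th powers, every element of $J(h)$ has $q$th power zero.

By Proposition \ref{connected} and Nakayama's lemma, $I$ is generated by at most $r$ elements. Hence so is $J(h)$, and $J(h)^{rq}=0$. Set $M=q^2/p$. Then $M\ge rq$, because $p^{r-1}\ge r$. Thus $h^M-1=(h-1)^M=0$, which says that $g^{q^3}=1$.
\end{proof}

\begin{prop}\label{fourth}
Without any assumption on $pR$, we have $g^{q^4}=1$.
\end{prop}
\begin{proof}
Let $B$ be an associative ring in which $p$ is nilpotent. For $z\in B$, define the finite sum
\[
\log(1+pz)=\sum_{j\ge1}(-1)^{j-1}\frac{p^j}{j}z^j .
\]
Each $p^j/j$ lies in $p\Z_{(p)}$, so the sum depends only on $pz$. It is compatible with ring maps. If $z$ and $z'$ commute, then
\[
\log\big((1+pz)(1+pz')\big)=\log(1+pz)+\log(1+pz'),
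\]
because this identity holds in the $p$-adic completion of $\Z[z,z']$. Moreover, $\log(1+p^2z)$ is $p^2z$ times a unit.

Put $h=g^{q^3}$. By Proposition \ref{cube}, applied over $R/pR$, we have $h\in1+pA^*$. Since $\Delta(h)=(h\otimes1)(1\otimes h)$, the element $X=\log h$ is primitive in $A^*$. As a linear form on $A$, it therefore vanishes on $1$ and on $I^2$. Lemma \ref{cotangent} gives $qX=0$, that is, $\log(h^q)=0$. But $h^q\in1+p^2A^*$. Hence $h^q=1$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{general}.}
By Lemma \ref{artin}, it suffices to treat $g\in G(R)$ with $R$ Artinian local and with algebraically closed residue field. In the notation of Proposition \ref{connected}, we have $g^{n/q}\in G^0(R)$. If $q=1$, then $g^n=1$. Otherwise Proposition \ref{fourth} shows that $g$ is killed by $nq^3$, which divides $n^4$. If $R$ contains a field, Proposition \ref{cube} shows that $g$ is killed by $nq^2$, which divides $n^3$. \qed

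\section{$G$ has order $p^2$: the construction}

We first work over $\Z[a_1,a_2]$. For pairs $\xi=(\xi_1,\xi_2)$ and $\eta=(\eta_1,\eta_2)$, put
\[
\tau(\xi)=a_1\xi_1+a_2\xi_2,\qquad\lambda(\xi)=1+\tau(\xi),\qquad \xi*\eta=\xi+\lambda(\xi)\eta .
\]
Then $\lambda(\xi*\eta)=\lambda(\xi)\lambda(\eta)$, and $*$ is associative with identity $0$. Over a ring in which $a_1,a_2$ are nilpotent, $*$ is a group law on the affine plane. Its powers and conjugations are
\begin{align}
\xi^{*m}&=\big(1+\lambda(\xi)+\dots+\lambda(\xi)^{m-1}\big)\xi,\tag{4a}\label{4a}\\
\Ad_\xi\eta&=\xi*\eta*\xi^{-1}=\eta+[\xi,\eta],\tag{4b}\label{4b}
\end{align}
where
\[
[\xi,\eta]=\tau(\xi)\eta-\tau(\eta)\xi=(\xi_1\eta_2-\xi_2\eta_1)\,(-a_2,\,a_1).
\]

Consider the integral polynomial
\[
C(\xi)=\frac{\lambda(\xi)^p-1-a_1^p\xi_1^p-a_2^p\xi_2^p}{p}.
\]
It is a polynomial in $a_1\xi_1$ and $a_2\xi_2$, of degree less than $p$ in each, with linear part $\tau$. Fix a decomposition $C=a_1C_1+a_2C_2$ by assigning each monomial of $C$ to an index $j$ such that $a_j\xi_j$ divides it. Then $C_j$ is $\xi_j$ plus monomials $\xi^\alpha$ with $|\alpha|\ge2$ and $\alpha_1,\alpha_2<p$, whose coefficients lie in $(a_1,a_2)$.

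Given elements $F_{ij}$ $(i,j=1,2)$ of a $\Z[a_1,a_2]$-algebra, define
\begin{align*}
\Phi_i&=\xi_i^p+F_{i1}C_1+F_{i2}C_2,\\
\nu_{ij}&=p\delta_{ij}-F_{ij}a_j^{p-1},\qquad \mu_i=F_{i1}a_2-F_{i2}a_1 .
\end{align*}
For a polynomial $P(\xi)$, write
\[
\partial P=P(\xi*\eta)-P(\xi)-\lambda(\xi)^pP(\eta).
\]
Finally, put $\Omega_j=\omega(\xi_j,\lambda(\xi)\eta_j)$.

\begin{lem}\label{coboundary}
There is a polynomial $\gamma\in\Z[a_1,a_2][\xi,\eta]$ with the following properties.

\noindent\emph{i)} $\partial\Phi_i=\nu_{i1}\Omega_1+\nu_{i2}\Omega_2+\mu_i\gamma$.

\noindent\emph{ii)} The value $\gamma_0$ of $\gamma$ at $a_1=a_2=0$ is bilinear in $\xi$ and $\eta$, and
\[
\gamma_0(\xi,\eta)-\gamma_0(\eta,\xi)=(1-p)(\xi_2\eta_1-\xi_1\eta_2).
\]
\end{lem}
\begin{proof}
i) We have $\partial(\xi_j^p)=p\Omega_j$ and $\partial(\lambda^p-1)=0$. Hence $\partial C=-a_1^p\Omega_1-a_2^p\Omega_2$. That is,
\[
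a_1(\partial C_1+a_1^{p-1}\Omega_1)+a_2(\partial C_2+a_2^{p-1}\Omega_2)=0 .
\]
Since $a_1,a_2$ is a regular sequence, there is a unique $\gamma$ with
\[
\partial C_1=-a_1^{p-1}\Omega_1+a_2\gamma,\qquad\partial C_2=-a_2^{p-1}\Omega_2-a_1\gamma .
\]
This gives i).

ii) Give the $\xi_j,\eta_j$ degree $1$ and the $a_j$ degree $-1$. Then $C_1$ is homogeneous of degree $1$, so $\gamma$ is homogeneous of degree $2$. It vanishes when $\xi=0$ and when $\eta=0$. Thus $\gamma_0$ is bilinear. The bilinear part of $\partial C_1$ is $(1-p)\tau(\xi)\eta_1$ plus the polarization of the quadratic part of $C_1$, which is symmetric. The bilinear part of $\Omega_1$ is also symmetric. Antisymmetrizing and dividing by $a_2$ gives the formula.
\end{proof}

\begin{lem}\label{power}
Let $R$ be a $\Z[a_1,a_2]$-algebra with elements $F_{ij}$ such that all $\nu_{ij}$ and $\mu_i$ vanish. Then $p\in(a_1,a_2)$ and $p^2=0$ in $R$. In $R[\xi]/(\Phi_1,\Phi_2)$ we have
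\[
\xi^{*p^2}=p\,\Big(1-\tbinom p2C(\xi)\Big)\,\tau(\xi)^{p-1}\,\xi .
\]
\end{lem}
\begin{proof}
The relations $p=F_{11}a_1^{p-1}=F_{22}a_2^{p-1}$ show that $p\in(a_1,a_2)$. Using $\mu_1=\mu_2=0$ and $\nu_{12}=0$, we get
\[
p^2=F_{11}F_{22}(a_1a_2)^{p-1}=F_{12}F_{21}(a_1a_2)^{p-1}=0 .
\]
Also $a_i^pF_{ij}=a_i^{p-1}a_jF_{ii}=pa_j$ for all $i,j$. So, modulo $\Phi_1,\Phi_2$,
\[
\lambda^p-1=pC+\sum_ia_i^p\xi_i^p=pC-\sum_{i,j}a_i^pF_{ij}C_j=pC-2pC=-pC .
\]
Hence $\sum_{j<p}\lambda^{pj}=p\big(1-\binom p2C\big)$. Moreover, $\sum_{j<p}\lambda^j\equiv\tau^{p-1}\pmod p$. The product of these two sums is $\sum_{j<p^2}\lambda^j$. The formula now follows from \eqref{4a} and $p^2=0$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{example}.}
Let $R$ be the ring in the theorem. It is the quotient by $(a_1^{2p},a_2^{2p})$ of
\[
\Z_p[[a_1,a_2]]/(p-a_1^pa_2^p),
\]
which is a two-dimensional regular local ring with regular parameters $a_1,a_2$. Hence $a_1^ia_2^j\ne0$ in $R$ for $i,j<2p$. In particular,
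\[
pa_2^{p-1}=a_1^pa_2^{2p-1}\ne0,\qquad pa_2^p=0 .
\]
Take $F_{1j}=a_2^pa_j$ and $F_{2j}=a_1^pa_j$, so that
\[
\Phi_1=\xi_1^p+a_2^pC,\qquad\Phi_2=\xi_2^p+a_1^pC .
\]
All $\nu_{ij}$ and $\mu_i$ vanish. By Lemma \ref{coboundary},
\[
\Phi_i(\xi*\eta)=\Phi_i(\xi)+\lambda(\xi)^p\Phi_i(\eta).
\]
Therefore the common zero scheme $G$ of $\Phi_1,\Phi_2$ contains $0$ and is closed under products. Taking $\eta=\xi^{-1}$ shows that it is closed under inverses. By Lemma \ref{free}, $G$ is a group scheme of order $p^2$.

By Lemma \ref{power}, the first coordinate of $\xi^{*p^2}$ is a unit times $p\,\tau(\xi)^{p-1}\xi_1$. On $G$ we have $p\xi_1^p=-pa_2^pC=0$. Thus
\[
p\,\tau(\xi)^{p-1}\xi_1=\sum_{j=1}^{p-1}\tbinom{p-1}{j}\,p\,a_1^{p-1-j}a_2^j\;\xi_1^{p-j}\xi_2^j .
\]
The monomials on the right belong to the basis of Lemma \ref{free}. The coefficient of $\xi_1\xi_2^{p-1}$ is $pa_2^{p-1}\neq0$. So $G$ is not killed by $p^2$. \qed

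\section{$G$ has order $p^2$: the upper bound}

We begin by reducing to a single special fiber.

\begin{lem}\label{degenerate}
Let $\Lambda$ be $\Z$ or $\F_p$, and let $N$ be a multiple of $p^2$. Suppose that $N$ kills every group scheme with special fiber $\alpha_p\times\alpha_p$ over an Artinian local $\Lambda$-algebra with algebraically closed residue field of characteristic $p$. Then $N$ kills every group scheme of order $p^2$ over a $\Lambda$-algebra.
\end{lem}
\begin{proof}
Let $\mathcal H$ be the affine $\Lambda$-scheme of finite type that parametrizes commutative Hopf algebra structures on the free module of rank $p^2$. Locally on the base, every group scheme of order $p^2$ is pulled back from $\mathcal H$. Let $K$ be the ideal defining the locus on which the $N$th power map is trivial. Its support $Z$, as a coherent sheaf, is closed. We must show that $Z$ is empty.

Let $z$ be a point of $\mathcal H$ with values in an algebraically closed field $\kk$. As in Lemma \ref{artin}, $z\notin Z$ if and only if every deformation of $G_z$ over an Artinian local $\Lambda$-algebra with residue field $\kk$ is killed by $N$. So membership in $Z$ depends only on the isomorphism class of $G_z$. Suppose that $z\in Z$. By Theorem \ref{Deligne} and Proposition \ref{connected}, $\kk$ has characteristic $p$ and $G_z$ is connected.

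Let $A_z$ be the coordinate ring of $G_z$, and $I_z$ its augmentation ideal. The Rees algebra of the $I_z$-adic filtration is a Hopf algebra, free of rank $p^2$ over $\kk[t]$. Its fibers at $t\ne0$ are isomorphic to $A_z$, and its fiber at $0$ is $\operatorname{gr}A_z$. Since $Z$ is closed, $\operatorname{gr}A_z$ also gives a point of $Z$.

The elements of degree one in $\operatorname{gr}A_z$ are primitive. By Proposition \ref{connected}, the corresponding group scheme is $\alpha_p\times\alpha_p$ or $\alpha_{p^2}$. The family
\[
\kk[t][x,y]/(x^p-ty,\ y^p),\qquad x,y\text{ primitive},
\]
degenerates $\alpha_{p^2}$ to $\alpha_p\times\alpha_p$. In either case $\alpha_p\times\alpha_p$ gives a point of $Z$, contrary to the hypothesis.
\end{proof}

From now on, $(R,\m)$ is Artinian local with residue field $\kk$ of characteristic $p$, and $A\otimes\kk=\bar A$. Choose lifts $x_1,x_2\in I$ of the primitive generators of $\bar A$, and write $x=(x_1,x_2)$. The monomials $x^\alpha$ with $0\le\alpha_1,\alpha_2<p$ form a basis of $A$. Coefficients are always taken in this basis and its tensor powers. Choose also $a_1,a_2\in\m$, and define a pair $\ee=(\ee_1,\ee_2)$ of elements of $\m(I\otimes I)$ by
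\begin{equation}\tag{5a}\label{5a}
x(gh)=x(g)*x(h)+\ee(g,h).
\end{equation}

For each basis monomial $x^\alpha$ with $|\alpha|\ge2$, let $j$ be the least index with $\alpha_j\ne0$, and put $t_\alpha=x_j\otimes(x^\alpha/x_j)$. In $\bar A\otimes\bar A$,
\begin{equation}\tag{5b}\label{5b}
\text{the coefficient of $t_\alpha$ in $d^1(x^\beta)$ is $\alpha_j$ if $\beta=\alpha$, and $0$ otherwise.}
\end{equation}
Note that $\alpha_j\neq0$ in $\kk$ and that $t_{(1,1)}=x_1\otimes x_2$.

\begin{lem}\label{normalize}
One can choose $x$ and $a_1,a_2$ so that the coefficients of $x_2\otimes x_1$ and of all $t_\alpha$ vanish in both $\ee_1$ and $\ee_2$.
\end{lem}
\begin{proof}
Suppose that these coefficients lie in $\m^l$. This holds at the start with $l=1$. Replace $x_i$ by $x_i+u_i$ and $a_j$ by $a_j+b_j$, where $b_j\in\m^l$ and $u_i=\sum_{|\alpha|\ge2}u_{i\alpha}x^\alpha$ with $u_{i\alpha}\in\m^l$. Modulo $\m^{l+1}$, the coefficients of $\ee_i$ change by those of
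\[
d^1(u_i)-(b_1x_1+b_2x_2)\otimes x_i .
\]
The tensor $d^1(u_i)$ is symmetric. So the coefficient of $x_2\otimes x_1$ minus that of $x_1\otimes x_2$ changes by $-b_2$ in $\ee_1$ and by $b_1$ in $\ee_2$. Choose $b_1,b_2$ to put both differences in $\m^{l+1}$. Then use \eqref{5b} to choose the $u_{i\alpha}$ so that all coefficients of the $t_\alpha$ lie in $\m^{l+1}$. The process stops because $\m$ is nilpotent.
\end{proof}

Fix such a choice, and put
\[
\fa=(a_1,a_2),\qquad\fb=\ct(\ee)\subseteq\m .
\]
We now compare \eqref{5a} with conjugation.

\begin{prop}\label{structure}
We have $\fa\fb=0$ and $\ee(g,h)=\ee(h,g)$. In particular, $G$ is commutative modulo $\fa$.
\end{prop}
\begin{proof}
Write ${}^gu=gug^{-1}$, and define a pair $E$ of elements of $I\otimes I$ by
\[
x({}^gu)=\Ad_{x(g)}x(u)+E(g,u).
\]
Set $\fe=\fa\fb+\ct(E)$. We show that $\fe=\m\fe$. In this proof, all congruences are modulo $\m\fe$. Functions with coefficients in $\fe$ thus become tensors over $\bar A$ with coefficients in the vector space $\fe/\m\fe$. Recall from \eqref{4b} that $\Ad_\xi\eta$ is affine in $\xi$ and linear in $\eta$.

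First, compute $x({}^{gh}u)=x({}^g({}^hu))$ in two ways. This gives
\[
E(gh,u)-E(g,{}^hu)-\Ad_{x(g)}E(h,u)=-[\ee(g,h),x(u)] .
\]
Since $G$ is commutative modulo $\m$, we obtain
\begin{align*}
&E(gh,u)-E(g,u)-E(h,u)\\
&\qquad\equiv-\big(\ee_1(g,h)x_2(u)-\ee_2(g,h)x_1(u)\big)(-a_2,a_1).
\end{align*}
Take the coefficients of $x_1(u)$ and $x_2(u)$. We find that each $a_j\ee_i$ is congruent to $d^1(v)$ for some $v\in(\fe/\m\fe)\otimes\bar A$ without constant term. By Lemma \ref{normalize} and \eqref{5b}, $v$ is a combination of $x_1$ and $x_2$. Hence $d^1(v)=0$. Thus
\begin{equation}\tag{5c}\label{5c}
\fa\fb\subseteq\m\fe,
\end{equation}
and $E(g,u)$ is additive in $g$ modulo $\m\fe$.

Second, compute $x({}^g(uv))=x({}^gu\,{}^gv)$ in two ways. The map $\Ad_\xi$ is an automorphism of $*$, and $\fa\ct(E)\subseteq\m\fe$. So
\[
E(g,uv)-E(g,u)-E(g,v)\equiv\ee({}^gu,{}^gv)-\Ad_{x(g)}\ee(u,v).
\]
Both conjugation and $\Ad$ are trivial modulo $\fa+\ct(E)$. The right side therefore has coefficients in $\fb(\fa+\ct(E))$, which lies in $\m\fe$ by \eqref{5c}. So $E$ is also additive in its second variable. By Proposition \ref{cohomology}, $E$ is congruent to a combination of the $x_i\otimes x_j$.

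Third, use $gh={}^g(hg)$ and $\Ad_\xi(\eta*\xi)=\xi*\eta$. This gives the exact identity
\begin{equation}\tag{5d}\label{5d}
\ee(g,h)-\ee(h,g)=[x(g),\ee(h,g)]+E(g,hg).
\end{equation}
We have $E(g,g)=0$ by definition. By \eqref{5c} and additivity, it follows that
\[
E(g,h)\equiv\ee(g,h)-\ee(h,g).
\]
On the right, the coefficient of $x_i\otimes x_i$ vanishes by antisymmetry. The coefficients of $x_1\otimes x_2$ and $x_2\otimes x_1$ vanish by Lemma \ref{normalize}. Hence $E\equiv0$.

Together with \eqref{5c}, this proves $\fe=\m\fe$. So $\fe=0$. The symmetry of $\ee$ now follows from \eqref{5d}.
\end{proof}

Next, we compare \eqref{5a} with $p$th powers. Let $-F_{ij}\in\m$ be the coefficient of $x_j$ in $x_i^p$. Define $\Phi_i$, $\nu_{ij}$ and $\mu_i$ as in Section 4, and put
\[
\rho_i=\Phi_i(x)\in I .
\]
By the form of $C_1$ and $C_2$, the coefficients of $x_1$ and $x_2$ in $\rho_i$ are zero.

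\begin{prop}\label{relations}
The elements $\nu_{ij}$ and $\mu_i$, and all coefficients of $\rho_1$ and $\rho_2$, lie in $\fb$.
\end{prop}
\begin{proof}
Evaluate $\Phi_i$ at \eqref{5a}, and apply Lemma \ref{coboundary}. We get
\begin{equation}\tag{5e}\label{5e}
\rho_i(gh)-\rho_i(g)-\lambda(x(g))^p\rho_i(h)=\sum_j\nu_{ij}\Omega_j+\mu_i\gamma+T_i .
\end{equation}
Here $\Omega_j$ and $\gamma$ are evaluated at $(x(g),x(h))$, and
\[
T_i=\Phi_i\big(x(g)*x(h)+\ee(g,h)\big)-\Phi_i\big(x(g)*x(h)\big)
\]
has coefficients in $\fb$. Pass to $R/\fb$, and let $\ff$ be the ideal generated by the elements in the statement. Modulo $\m\ff$, equation \eqref{5e} reads
\[
d^1(\rho_i)=\nu_{i1}\omega(x_1)+\nu_{i2}\omega(x_2)+\mu_i\gamma_0 .
\]
By Lemma \ref{coboundary} ii), $\gamma_0$ is bilinear and is not symmetric modulo $p$. Proposition \ref{cohomology} shows that $\nu_{ij},\mu_i\in\m\ff$. It then shows that $\rho_i$ is a combination of $x_1,x_2$ modulo $\m\ff$. The coefficients of this combination are zero. Thus $\ff=\m\ff$, and $\ff=0$.
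\end{proof}

\noindent\textbf{Proof of Theorem \ref{sharp} (1).}
By Lemma \ref{degenerate}, we may use the setting above. Let $g\in G(A)$ be the universal point. Modulo $\fb$, the group law is $*$, and the hypotheses and relations of Lemma \ref{power} hold by Proposition \ref{relations}. Therefore
\[
p\in\fa+\fb,\qquad p^2\in\fb,\qquad\ct\big(x(g^{p^2})\big)\subseteq p\fa+\fb .
\]
Modulo $\fa$, the group scheme is commutative, so Theorem \ref{Deligne} gives $\ct(x(g^{p^2}))\subseteq\fa$. Hence $g^{p^2}$ is the identity modulo
\[
\fn=\fa\cap(p\fa+\fb)=p\fa+(\fa\cap\fb).
\]
Since $\fa\fb=0$, we have $p^2\fa=0$ and $(\fa+\fb)(\fa\cap\fb)=0$. It follows that $p\fn=0$ and $\fn^2=0$. In $A^*\otimes A$, write $g^{p^2}=1+y$, where $y$ has coefficients in $\fn$. Then $g^{p^3}=(1+y)^p=1$. \qed

\section{$G$ has order $p^2$ and $R$ has characteristic $p$}

We keep the notation of Section 5 and assume that $pR=0$. We construct a commutative group scheme $G'$ with the same correction term $\ee$, and then apply Deligne's theorem to $G'$.

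The $\nu_{ij}=-F_{ij}a_j^{p-1}$ lie in $\fb$, so they are killed by $\fa$. Every polynomial with coefficients in $\fb$ is likewise killed by $\fa$. We use this repeatedly.

\begin{lem}\label{exact}
We have $\mu_1=\mu_2=0$ and $a_l^pF_{ij}=0$ for all $i,j,l$. Moreover,
\begin{equation}\tag{6a}\label{6a}
\rho_i(gh)-\rho_i(g)-\rho_i(h)=\sum_j\nu_{ij}\omega(x_j)+\ee_i^p+\sum_jF_{ij}\ee_j .
\end{equation}
\end{lem}
\begin{proof}
Since $C_j\equiv\xi_j\pmod\fa$, we have $T_i=\ee_i^p+\sum_jF_{ij}\ee_j$. So \eqref{5e} is \eqref{6a} with the extra term $\mu_i\gamma_0$ on the right. The tensors $\omega(x_j)$ and $\ee_j$ are symmetric. So is $\rho_i(gh)$, because $\rho_i\in\fb A$ and $G$ is commutative modulo $\fa$. Antisymmetrizing and using Lemma \ref{coboundary} ii), we get $\mu_i=0$. Consequently,
\[
a_l^pF_{ij}=a_l^{p-1}a_jF_{il}=-a_j\nu_{il}=0 .\qedhere
\]
\end{proof}

Define a commutative and associative law $\circ$ on pairs by
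\[
(\xi\circ\eta)_j=\xi_j+\eta_j+a_j\xi_j\eta_j .
\]
Let $\ell_j$ be the image in $R[\xi_j]$ of the integral polynomial
\[
\frac{(1+a_j\xi_j)^p-1-a_j^p\xi_j^p}{pa_j}.
\]
Then $\ell_j\equiv\xi_j\pmod\fa$. The calculation in Lemma \ref{coboundary}, in one variable, gives
\begin{equation}\tag{6b}\label{6b}
\ell_j(\xi\circ\eta)=\ell_j(\xi)+(1+a_j\xi_j)^p\ell_j(\eta)-a_j^{p-1}\omega\big(\xi_j,(1+a_j\xi_j)\eta_j\big).
\end{equation}
Regard $\rho_i$ and $\ee_i$ as polynomials with coefficients in $\fb$, by means of their basis expansions. By Lemma \ref{free}, $A=R[\xi]/(\Phi_1-\rho_1,\Phi_2-\rho_2)$. Put
\[
\Phi_i'=\xi_i^p+\sum_jF_{ij}\ell_j,\qquad A'=R[\xi]/(\Phi_1'-\rho_1,\ \Phi_2'-\rho_2).
\]
Write $x'$ for the image of $\xi$ in $A'$. The algebra $A'$ is free of rank $p^2$, and $A'/\fa A'=A/\fa A$. Since $\fb$ is an $R/\fa$-module, we obtain identifications
\begin{equation}\tag{6c}\label{6c}
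\fb A'^{\otimes m}=\fb\otimes_{R/\fa}(A/\fa A)^{\otimes m}=\fb A^{\otimes m}.
\end{equation}
They are compatible with the evaluation of polynomials whose coefficients lie in $\fb$. Also, by Lemma \ref{exact} and the defining relations,
\begin{equation}\tag{6d}\label{6d}
a_i^px_i^p=0\ \text{ in }A,\qquad a_i^p(x_i')^p=0\ \text{ in }A' .
\end{equation}

\begin{prop}\label{companion}
The formula
\[
x'(gh)=x'(g)\circ x'(h)+\ee\big(x'(g),x'(h)\big)
\]
makes $G'=\Spec A'$ a commutative group scheme of order $p^2$, which agrees with $G$ modulo $\fa$.
\end{prop}
\begin{proof}
We first check that the formula respects the relations. Write $\xi=x'(g)$ and $\eta=x'(h)$. By \eqref{6b}, \eqref{6d} and Lemma \ref{exact},
\[
\Phi_i'(\xi\circ\eta)=\rho_i(\xi)+\rho_i(\eta)+\sum_j\nu_{ij}\omega(\xi_j,\eta_j).
\]
Adding $\ee(\xi,\eta)$ to the argument adds $\ee_i^p+\sum_jF_{ij}\ee_j$ to this value. Thus $(\Phi_i'-\rho_i)(\xi\circ\eta+\ee)$ lies in $\fb A'^{\otimes2}$. Under \eqref{6c}, it corresponds to the difference of the two sides of \eqref{6a}. So it is zero.

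The law has identity $0$. It is commutative by Proposition \ref{structure}, and it agrees with \eqref{5a} modulo $\fa$. The law $\circ$ is associative and $\fa\fb=0$. Hence associativity of the new law is equivalent to
\[
\ee(g,h)+\ee(gh,u)=\ee(h,u)+\ee(g,hu)
\]
in $\fb A'^{\otimes3}$. For the same reason, this identity in $\fb A^{\otimes3}$ expresses the associativity of $G$. So it holds, by \eqref{6c}.

Finally, the identity map of $A'$ is convolution invertible modulo the nilpotent ideal $\fa$. It is therefore convolution invertible, and $A'$ has an antipode.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{sharp} (2).}
By Lemma \ref{degenerate} with $\Lambda=\F_p$, we may use the setting above. Let $g$ and $g'$ be the universal points of $G$ and $G'$. Since $\fa\fb=0$, induction on $m$ gives
\[
x(g^m)=x^{*m}+\sum_{j=1}^{m-1}\ee(g^j,g),\qquad
x'(g'^m)=(x')^{\circ m}+\sum_{j=1}^{m-1}\ee(g'^j,g').
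\]
The two sums correspond under \eqref{6c}. Take $m=p^2$. In characteristic $p$,
\[
x^{*p^2}=\tau(x)^{p^2-1}x,\qquad\big((x')^{\circ p^2}\big)_i=a_i^{p^2-1}(x_i')^{p^2}.
\]
Both vanish by \eqref{6d}, since $\tau(x)^p=a_1^px_1^p+a_2^px_2^p$ and $p^2-1\ge p$. By Theorem \ref{Deligne} and Proposition \ref{companion}, $g'^{p^2}=1$. Hence the sum for $G'$ is zero. So is the sum for $G$, and $g^{p^2}=1$. \qed

\medskip
\noindent\textbf{Proof of Corollary \ref{cubefree}.}
For the upper bounds, use Lemma \ref{artin} and Proposition \ref{connected}. Since $n$ is cube-free, $G^0$ has order $1$, $p$ or $p^2$. In the first two cases, $G$ is killed by $n$, by Theorem \ref{Deligne}. In the third case, Theorem \ref{sharp} shows that $G$ is killed by $np$, and by $n$ if the base contains a field.

Conversely, suppose that $N$ kills every group scheme of order $n$. The constant group $\Z/n\Z$ shows that $n\mid N$. Let $p^2\mid n$, and let $G$ be the group scheme of Theorem \ref{example}. Then $G\times\Z/(n/p^2)\Z$ has order $n$, so $N$ kills $G$. Now $G$ is killed by $p^3$ but not by $p^2$. Hence $p^3\mid N$. \qed

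\end{document}
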